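\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Critical fixed points of majority-rule and Kadanoff renormalization for every block size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
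We study the block-spin renormalization group on $\Z^2$: each $b\times b$ block of spins is replaced by its majority, with ties broken by a fair coin, and the operation is iterated. Let $T$ be the resulting map on measures and $\mu$ the critical Ising measure.

For every $b\ge2$, including the classical $2\times2$ and $3\times3$ rules, the two-point function of $T^n\mu$ is of order $|x|^{-1/4}$, uniformly in $n$. Moreover, $T$ has a translation-invariant, tail-trivial fixed point with the same decay, which is built locally from the continuum Ising magnetization field. Both results extend to Kadanoff's randomized transformation when its parameter exceeds an explicit threshold. Below a second explicit threshold, the critical model flows to independent spins instead.
\end{abstract}

\noindent\textbf{MSC 2020.} 82B28, 82B20, 82B27, 60K35.

\smallskip
\noindent\textbf{Keywords.} renormalization group, majority rule, Kadanoff transformation, critical Ising model, fixed point, influences.

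\section{Introduction}

\subsection{Model and Main Results}
We first define the transformations and then say what is proved about them.

\paragraph{The transformation.}
Fix $b\ge2$, and put $Q=\{0,\dots,b-1\}^2$ and $N=b^2$. Let $\xi$ be a symmetric real random variable without atoms. Put $g(t)=\E\sgn(t+\xi)$, and assume $g(N)>0$. If $\sigma\in\{\pm1\}^{\Z^2}$ has law $\nu$, then $T\nu$ is the law of
\[
\sigma'_x=\sgn\Bigl(\sum_{y\in bx+Q}\sigma_y+\xi_x\Bigr),\qquad x\in\Z^2,
\]
where the $\xi_x$ are independent copies of $\xi$. The map $T$ is weakly continuous. Taking $\xi$ uniform on $(-1,1)$ gives the \emph{majority rule}. Taking $g(t)=\tanh(pt)$ gives the \emph{Kadanoff transformation} with parameter $p>0$.

\paragraph{Notation.}
Let $\mu$ be the Gibbs measure of the nearest-neighbour Ising model on $\Z^2$ at the critical temperature and zero field. Distances are in the maximum norm, and $\Lambda_R=[-R,R]^2\cap\Z^2$. Let $M:[-1,1]^Q\to[-1,1]$ be the multilinear function that equals $g(\sum_iy_i)$ on $\{\pm1\}^Q$. It is odd, and $0\le\partial_iM\le1$. The \emph{gain} and the \emph{maximal gain} of the rule are
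\[
\lambda=N\,\partial_iM(0)=\E[\Sigma\,g(\Sigma)],\qquad \bar\lambda=N\max\partial_iM,
\]
where $\Sigma$ is a sum of $N$ independent fair signs.

We call a measure $\nu$ \emph{$(c,C)$-critical} if it is invariant under translations and the global spin flip, and
\begin{gather}
c\,|x|^{-1/4}\le\nu(\sigma_0\sigma_x)\le C\,|x|^{-1/4}\qquad(x\ne0),\label{eq:two}\\
|\nu(E\cap E')-\nu(E)\nu(E')|\le C\,(r/R)^{c}\qquad(1\le r\le R).\label{eq:mix}
\end{gather}
Here $E$ is any event determined in $\Lambda_r$ and $E'$ any event determined outside $\Lambda_R$. These conditions survive weak limits, and \eqref{eq:mix} makes the tail $\sigma$-field trivial.

\begin{theorem}[Main result]\label{thm:main}
Let $b\ge2$.

\emph{(i) The trajectory stays critical.} If $\lambda>b^{1/8}$, there are $0<c<C<\infty$ such that $T^n\mu$ is $(c,C)$-critical for every $n\ge0$.

\emph{(ii) There is a critical fixed point.} If $\lambda>b^{1/8}$, there is a measure $\nu_*$ with $T\nu_*=\nu_*$ that is $(c,C)$-critical for some $0<c<C<\infty$. It is the law of spins that are conditionally independent given the continuum Ising magnetization field. The conditional mean at $x$ is a fixed function of the field in $x+[0,1)^2$.

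\emph{(iii) Weak rules lose criticality.} If $\bar\lambda<b^{1/8}$, then $T^n\mu$ converges weakly to the law of independent fair signs.

The majority rule satisfies $\lambda>b^{1/8}$ for every $b\ge2$.
\end{theorem}

The last sentence follows from H\"older's inequality: $\E|\Sigma|\ge(\E\Sigma^2)^{3/2}(\E\Sigma^4)^{-1/2}\ge b/\sqrt3$, and $2^{7/8}>\sqrt3$.

For the Kadanoff transformation with $b=2$ one has $\lambda=\tanh2p+\frac12\tanh4p$ and $\bar\lambda=2\tanh2p$. So (i) and (ii) apply for $p\ge0.38$, and (iii) applies for $p\le0.30$. For $b=3$ the corresponding ranges include $p\ge0.15$ and $p\le0.12$. In general $Np-N^2p^3\le\lambda\le\bar\lambda\le Np$, so both thresholds are $b^{-15/8}(1+O(b^{-7/4}))$.

We do not prove that $T^n\mu$ converges in case (i), nor that $\nu_*$ is unique or Gibbsian. The range $\lambda\le b^{1/8}\le\bar\lambda$ is not covered.

\subsection{AI Use}
This paper was written by an AI system. Its proofs have not been checked by a human referee.

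\subsection{Proof ideas}
After $n$ steps, the conditional mean of a block spin is an odd increasing function $F$ of the Ising spins in a square $B$ of side $L=b^n$. We follow two numbers. The first, $m(F)$, is the response of $F$ to a plus boundary at distance $R\to\infty$, in units of $(L/R)^{1/8}$. A lower bound on it gives \eqref{eq:two}. The second, $s(F)$, is the response to a plus boundary on $B$ itself. One step multiplies $m$ by at least $\lambda b^{-1/8}(1-s)^{N-1}$ (Lemma~\ref{lem:gain}). So $m$ cannot tend to zero, provided that small $m$ forces small $s$.

The obstacle is that $F$ might be correlated with the outside of $B$ through microscopic detail along $\partial B$, which a distant boundary does not see. Since $b$ is fixed, there is no small parameter to exclude this. We use the recursion instead. A sub-block touching $\partial B$ can be forced to either sign by an event in its interior. These events are conditionally independent over all positions and a sparse set of depths. Bessel's inequality then bounds the sum of the squared influences over all those depths at once, so the sum is small at one of them. At that depth the Efron--Stein inequality allows us to resample $\partial B$ (Proposition~\ref{prop:reg}).

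This gives the implication from $m$ to $s$ for typical boundary conditions. A recursion along the sides of $B$ extends it to the plus boundary (Proposition~\ref{prop:sm}). The same resampling shows that block spins, seen from outside their blocks, form an asymptotically compact family. Finally $m$ is concave, so a lower bound on $m$ defines an invariant convex set, and Schauder's theorem gives the fixed point.

\subsection{Related work}
The picture of a critical point as a fixed point of a block-spin map is due to Kadanoff \cite{Kad} and Wilson \cite{Wil}. The majority rule was used by Niemeijer and van Leeuwen \cite{NvL}, and its randomized form by Kadanoff and Houghton \cite{KH}. Monte Carlo renormalization \cite{Swe} presupposes the fixed point. Bell and Wilson \cite{BW} explained in perturbation theory why a nonlinear rule should need no tuning of the field normalization. Theorem~\ref{thm:main} is a non-perturbative form of their prediction.

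The closest rigorous work is that of Higuchi and Lang \cite{HL}, who also treat the Kadanoff transformation as a map on measures. They show that the planar Ising model flows to a trivial fixed point away from criticality, and they leave the critical point open. For large $p$ they also obtain extremal fixed points that are not product measures, without relating them to the critical model. Arz \cite{Arz} recently used a cluster representation to prove convergence to trivial fixed points for a class of $2\times2$ rules, again away from criticality.

A separate question is whether one step defines a Hamiltonian. See van Enter, Fern\'andez and Sokal \cite{EFS} for obstructions, and Kennedy \cite{Ken} and Haller and Kennedy \cite{HK} for results near the critical temperature. Kennedy and Rychkov \cite{KR} note the absence of a rigorous theory of nontrivial fixed points for these maps, and develop tensor renormalization as an alternative. Such fixed points are known for hierarchical models \cite{BS}. The scaling limit of Camia, Garban and Newman \cite{CGN} gives one for \emph{linear} block spins. Taking its signs does not settle the problem for the majority rule, since an iterated majority differs from the majority of a larger block \cite{EFS}.

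Our inputs are the crossing bounds of Duminil-Copin, Hongler and Nolin \cite{DHN}, Wu's exponent \cite{Wu} and, for part (ii) only, \cite{CGN}. That majority amplifies a small bias goes back to von Neumann \cite{vN}, and decoupling along circuits follows Kesten \cite{Kes}. Proposition~\ref{prop:reg} is similar in purpose to the gluing theorem of Schramm and Smirnov \cite{SS}. Ahlberg, Griffiths, Morris and Tassion \cite{AGMT} combine the Efron--Stein inequality with squared influences for Voronoi percolation.

\subsection{Outline}
Section~\ref{sec:traj} contains the lattice estimates and proves parts (i) and (iii). Section~\ref{sec:fixed} passes to the continuum and proves part (ii).

\section{The critical trajectory}\label{sec:traj}

Throughout, $c$ and $C$ are positive constants depending only on $b$ and the law of $\xi$, and subscripts record any further dependence. For a rectangle $A\subset\Z^2$, let $\partial A$ be the set of its sites that have a neighbour outside $A$, and call $A\setminus\partial A$ its interior. Put $\mu_A^+=\mu(\cdot\mid\sigma_{\partial A}=+)$ and $\mu_R^+=\mu_{\Lambda_R}^+$. For a square $A$, let $A^*$ be the concentric square with three times the side.

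\subsection{Preliminaries on the Ising model}
We use four standard facts; see \cite{Gri} for the first two.
\begin{enumerate}[label=(P\arabic*),itemsep=2pt]
\item The measure $\mu$ is a Markov field, and its finite marginals satisfy the FKG lattice condition. Given finitely many spins, it is positively associated and stochastically increasing in those spins.
\item Let $\phi^W$ be the critical random-cluster measure with $q=2$ in which the finite set $W$ is wired, and put $\phi=\phi^\emptyset$. Sample $\omega\sim\phi^W$. Give the sign $+$ to the clusters that meet $W$, and independent fair signs to the others. The result has law $\mu(\cdot\mid\sigma_W=+)$. If $F$ and $G$ are odd and increasing, then $\E[F\mid\omega]\ge0$, and $\E[FG\mid\omega]\ge0$ by Harris' inequality.
\item A rectangle has an open crossing, and likewise a dual crossing, with probability bounded below in terms of its aspect ratio alone, whatever the boundary conditions \cite[Theorem~1]{DHN}. By the FKG inequality the same holds for circuits in annuli.
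\item One has $\mu(\sigma_0\sigma_x)\asymp|x|^{-1/4}$ and $\mu_R^+(\sigma_0)\asymp R^{-1/8}$ \cite{Wu}, \cite[Section~5]{DHN}. By (P3) and the usual gluing, for $r\ge1$, $R\ge2r$ and $|x|\ge3r$,
\[
\phi^{\partial\Lambda_R}(\Lambda_r\lra\partial\Lambda_R)\asymp(r/R)^{1/8},\qquad
\phi(\Lambda_r\lra x+\Lambda_r)\asymp(r/|x|)^{1/4}.
\]
\end{enumerate}
Connections always refer to open paths, not to the wiring.

\begin{definition}[Separated pairs]
A pair $(V,Z)$ is \emph{$\delta$-separated at scale $L$} if there are disjoint rectangles $D_i$ in a square of side $3L$ such that $Z=\bigcup_i\partial D_i$, $V\subset\bigcup_iD_i$ and $\dist(V,Z)>\delta L\ge4$.
\end{definition}

At most $C\delta^{-2}$ of the rectangles meet $V$, and only these will matter.

\begin{lemma}[Weak dependence]\label{lem:density}
Let $\rho$ be the density of the law of $(\sigma_V,\sigma_Z)$ under $\mu$ with respect to the product of its two marginals. If $(V,Z)$ is $\delta$-separated, then $\rho\le C_\delta$. If $V=\Lambda_r$ and $Z$ is a finite set outside $\Lambda_R$, with $R\ge2r$, then $\rho\le1+C(r/R)^c$.
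\end{lemma}

\begin{proof}
Let $\pi(v,z)$ be the joint law. By the lattice condition, the ratio
\[
\frac{\pi(v,z)\pi(-,-)}{\pi(v,-)\pi(-,z)}
\]
increases in $v$ and in $z$. So it lies between $1$ and its value $\kappa$ at $(+,+)$. Thus $\pi$ is a product function times a factor in $[1,\kappa]$, which gives $\rho\le\kappa^2$. By spin-flip symmetry and the random-cluster expansion,
\[
\kappa^{-1/2}=\pi(+,-)/\pi(+,+)=\phi^{V\cup Z}(V\nlra Z).
\]
In the first case, apply (P3) to a dual circuit between $V\cap D_i$ and $\partial D_i$ for each $i$. In the second, apply it to the successive dyadic annuli between $\Lambda_r$ and $\Lambda_R$.
\end{proof}

\subsection{The response to a distant boundary}
For an odd increasing function $F$ of finitely many spins, define
\[
\mm(F)=\liminf_{R\to\infty}R^{1/8}\mu_R^+(F)\ \ge0 .
\]
This functional is positively homogeneous and superadditive. It is translation invariant, because $\mu_A^+(F)$ decreases as $A$ grows. When $F$ is given as a function on a square of side $L$, we put $m(F)=L^{-1/8}\mm(F)$.

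\begin{lemma}[Comparison of responses]\label{lem:comp}
Let $F$ be odd and increasing.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $F$ depends on the spins in a square $A$ of side $\ell$, then $\mm(F)\le C\ell^{1/8}\mu_A^+(F)$.
\item If $F$ depends on $\sigma_V$, and $(V,Z)$ is $\delta$-separated at scale $L$, then
\[
\mu(F\mid\sigma_Z=+)\le C_\delta L^{-1/8}\mm(F).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Use (P2) with $W=\partial\Lambda_R$ and $R$ large.

(a) If $A\nlra\partial\Lambda_R$, then $\E[F\mid\omega]=0$. This event is determined by the edges not contained in $A$. Given those edges and $\sigma_{\partial A}$, the mean of $F$ is at most $\mu_A^+(F)$. Now apply (P4).

(b) Let $\mathcal G$ be the event that each $D_i$ meeting $V$ contains an open circuit around $V\cap D_i$, and that the outermost such circuit $\Gamma_i$ is connected to $\partial\Lambda_R$. It occurs when the following increasing events all do:
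\begin{itemize}[itemsep=0pt]
\item each such $D_i$ has an open circuit running within distance $\delta L/2$ of $\partial D_i$;
\item an annulus of size $CL$ around the square of side $3L$ contains an open circuit;
\item for each such $D_i$, the ball of radius $\delta L/4$ about a fixed site of $V\cap D_i$ is connected to the outside of that annulus;
\item the square of side $3L$ is connected to $\partial\Lambda_R$.
\end{itemize}
By (P3), (P4) and the FKG inequality, $\mathcal G$ has probability at least $c_\delta(L/R)^{1/8}$.

The circuits $\Gamma_i$ and the event $\mathcal G$ are determined by the edges on or outside the circuits. Given those edges, on $\mathcal G$, the spins inside have plus boundary conditions. The conditional mean of $F$ is then at least $\mu(F\mid\sigma_Z=+)$, by (P1). Off $\mathcal G$ we use $\E[F\mid\omega]\ge0$.
\end{proof}

Let $B=[0,L)^2\cap\Z^2$ and $F:\{\pm1\}^B\to[-1,1]$. Write $F^x$ for the translate of $F$ to $Lx+B$. Let $\nu_F$ be the law of spins that, given $\sigma\sim\mu$, are independent with means $F^x(\sigma)$.

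\begin{lemma}[A criterion for criticality]\label{lem:crit}
If $F$ is odd and increasing and $m(F)\ge a>0$, then $\nu_F$ is $(c_a,C)$-critical.
\end{lemma}

\begin{proof}
The symmetries are clear, and Lemma~\ref{lem:density} gives \eqref{eq:mix}. For $x\ne0$ we have $\nu_F(\sigma_0\sigma_x)=\mu(FF^x)$. Since $\E[FF^x\mid\omega]=0$ unless $B\lra Lx+B$, the upper bound in \eqref{eq:two} follows from (P4).

For the lower bound, first let $|x|\ge5$. With probability at least $c|x|^{-1/4}$, the annulus $\Lambda_{2L}\setminus\Lambda_L$ and its translate by $Lx$ contain open circuits, and the two outermost circuits are connected. Condition on the edges on or outside them, and on their common sign. The two insides are independent, so the mean of $FF^x$ is at least $\mu_{2L}^+(F)^2\ge c\,m(F)^2$, by Lemma~\ref{lem:comp}(a). Off this event $\E[FF^x\mid\omega]\ge0$.

For $|x|\le4$, use a single circuit in $\Lambda_{10L}\setminus\Lambda_{5L}$. Inside it, positive association gives the lower bound $\mu_{10L}^+(F)\mu_{10L}^+(F^x)\ge c\,m(F)^2$.
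\end{proof}

\subsection{Trees of block spins}
Let $B$ be a square of side $L=b^n$. Divide it into $N$ equal squares, its \emph{children}, and continue recursively. The \emph{blocks of depth $j$} are the resulting squares of side $b^{-j}L$.

\begin{definition}[Trees]
For $k\le n$, a \emph{$k$-tree} on $B$ is a family of odd increasing functions $F_A:\{\pm1\}^A\to[-1,1]$, indexed by the blocks of depth at most $k$. For $A$ of depth less than $k$ we require
\[
F_A=M\bigl((F_{A'})_{A'\text{ a child of }A}\bigr).
\]
We call $F_B$ a \emph{$k$-tree function}.
\end{definition}

The functions at depth $k$ need not be translates of one another. A $(k+1)$-tree restricts to a $k$-tree, and the part of a $k$-tree below a block of depth $j$ is a $(k-j)$-tree.

We realize a tree by random signs $S_A$, using independent variables $\xi_A$. At depth $k$, let $\xi_A$ be uniform on $(-1,1)$ and put $S_A=\sgn(F_A+\xi_A)$. At smaller depths, let $\xi_A$ be a copy of $\xi$ and put $S_A=\sgn(\sum_{A'}S_{A'}+\xi_A)$, summing over the children. Write $\Pp$ and $\E$ for the joint law with $\sigma\sim\mu$. Then $\E[S_A\mid\sigma]=F_A$. Each $S_A$ is odd and increasing in the spins and the $\xi$'s together. Put
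\[
f_A=\mu(F_A\mid\sigma_{\partial A}),\qquad s(F_A)=\mu_A^+(F_A)=\max|f_A| .
\]
The function $f_A$ is odd and increasing. By the Markov property and multilinearity,
\begin{equation}\label{eq:markov}
\mu(F_A\mid\text{the spins off the interiors of the children of }A)=M\bigl((f_{A'})_{A'}\bigr).
\end{equation}

Let $A$ have depth at most $k-3$. Its \emph{core} consists of its great-grandchildren that do not meet $\partial A$. Let $H_A^+$ be the event that $S=+1$ on all core blocks, and that $\xi>0$ at $A$, its children and its grandchildren. Define $H_A^-$ with the opposite signs.

\begin{lemma}[Forcing a block spin]\label{lem:force}
Let $A$ have depth at most $k-3$ and side $b^3\ell$. On $H_A^\pm$ we have $S_A=\pm1$. If $W$ is a finite set at distance at least $\ell/2$ from the core, then $\Pp(H_A^\pm\mid\sigma_W)\ge c$. In particular $s(F_A)\le1-c$.
\end{lemma}

\begin{proof}
Consider a grandchild of $A$ other than the four in the corners. At least $b(b-1)\ge N/2$ of its children lie in the core, so its sign is $+$ on $H_A^+$. Each child of $A$ contains at most one corner grandchild, so all children have sign $+$. Hence $S_A=+1$.

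For a core block $A'$, facts (P1)--(P3) give
\[
\Pp(S_{A'}=+1\mid\sigma_W)\ge\Pp(S_{A'}=+1\mid\sigma_W=-)\ge\tfrac12\phi^W(A'\nlra W)\ge c .
\]
Positive association now bounds $\Pp(H_A^+\mid\sigma_W)$ from below, and $H_A^-$ is symmetric. For the last claim take $W=\partial A$.
\end{proof}

\begin{lemma}[Gain in one step]\label{lem:gain}
Let $A$ have depth less than $k$, and suppose $s(F_{A'})\le s\le1$ for all its children $A'$. Then
\[
\mm(F_A)\ge\frac\lambda N(1-s)^{N-1}\sum_{A'}\mm(F_{A'}).
\]
Consequently $m(F_A)\le C^jm(F_B)$ for every block $A$ of depth $j\le k-3$.
\end{lemma}

\begin{proof}
The derivative $\partial_iM(y)$ is a combination, with non-negative coefficients, of the products $\prod_{l\ne i}(1\pm y_l)$. On $[-s,s]^Q$ it is therefore at least $a=(1-s)^{N-1}\lambda/N$. So $M((f_{A'})_{A'})-a\sum_{A'}f_{A'}$ is odd and increasing in $\sigma$, and has non-negative mean under $\mu_R^+$. By \eqref{eq:markov}, $\mu_R^+(F_A)\ge a\sum_{A'}\mu_R^+(F_{A'})$, which proves the first claim. The second follows by iteration and Lemma~\ref{lem:force}.
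\end{proof}

\subsection{Regularity at the boundary of a block}

\begin{lemma}[Points are negligible]\label{lem:points}
Given $q$ and $\eps>0$, the following holds for all small $\delta>0$ and all $k\ge k(q,\eps,\delta)$. If $W\subset B$ is covered by $q$ balls of radius $\delta L$, then $\E[S_B\mid\sigma_W=+]\le\eps$ for every $k$-tree on $B$.
\end{lemma}

\begin{proof}
We work under $\Pp(\cdot\mid\sigma_W=+)$. Fix $J$, and take $\delta<b^{-J}$ and $k\ge J+3$ with $\delta b^k\ge4$. Let $\mathcal A$ be the set of blocks of depth $J$ within distance $b^{-J}L$ of one of the $q$ centres. There are at most $9q$ of them, and they cover $W$.

Fix $A\in\mathcal A$, and let $A_i$ be the block of depth $i$ containing it. Call $i\in[1,J]$ \emph{clean} if no sibling of $A_i$ contains a member of $\mathcal A$. At least $J-9q$ depths are clean. Say that $A$ is \emph{screened} at a clean depth $i$ if the signs of the siblings of $A_i$ all agree with $\sgn\xi_{A_{i-1}}$. In that case $S_{A_{i-1}}$ equals this common sign, whatever $S_{A_i}$ is.

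Screening at smaller depths depends only on spins outside $A_{i-1}$ and on $\xi$'s of blocks not contained in $A_{i-1}$. The siblings of $A_i$ do not meet $W$. So, by Lemma~\ref{lem:force}, screening at a clean depth has conditional probability at least $c$ given what happened at smaller depths. Hence the event $\mathcal E$ that every member of $\mathcal A$ is screened somewhere fails with probability at most $9q(1-c)^{J-9q}$. Choose $J$ to make this less than $\eps/2$.

The variable $S_B\mathbf 1_{\mathcal E}$ is an odd function of the $\xi$'s and the spins in $B'=B\setminus\bigcup\mathcal A$. By (P2), its mean is at most $\phi^W(W\lra B')$. An open path from $W$ to $B'$ crosses, for one of the centres, all the dyadic annuli between the radii $\delta L$ and $b^{-J}L$. At most $3q$ of these annuli meet $W$. Each of the others contains a dual circuit with conditional probability at least $c$. Therefore
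\[
\phi^W(W\lra B')\le q(1-c)^{\log_2(b^{-J}/\delta)-3q-1},
\]
which is less than $\eps/2$ for small $\delta$.
\end{proof}

The next proposition is the main estimate. Up to a small error, the boundary of a block affects its sign only through spins at a macroscopic distance from the part of the boundary that we retain.

\begin{proposition}[Boundary regularity]\label{prop:reg}
For every $\eps>0$ there are $\delta>0$ and integers $r,k$ with the following property. For each square $B$ of side $L=b^n\ge b^k$ there is a list of $r$ pairs $(V,Z)$, each $\delta$-separated at scale $L$ and with $V\subset\partial B$. For every $k$-tree on $B$, some pair in the list satisfies
\[
\|f_B-f'\|_1\le\eps,\qquad\bigl\|f'-\E[h\mid\sigma_V]\bigr\|_1\le\eps,
\]
where $f'=\E[S_B\mid\sigma_V]$ and $h=\E[S_B\mid\sigma_Z]$.
\end{proposition}

\begin{proof}
We choose $r$ first, then $\delta$, and then $k\ge4r+3$.

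\smallskip\noindent\emph{Step 1: a depth with small influences.}
For $j\in\{4,8,\dots,4r\}$, let $\mathcal B_j$ be the set of blocks of depth $j$ that meet $\partial B$. Put $\mathcal B=\bigcup_j\mathcal B_j$ and $Y=\bigcup_{A\in\mathcal B}\partial A$. Let $S^{A,\pm}$ be the value of $S_B$ when $S_A$ is replaced by $\pm1$ in the recursion, and set
\[
I_A=\E[S^{A,+}-S^{A,-}\mid\sigma_Y]\ge0,\qquad G_A=\mathbf 1_{H_A^+}-\mathbf 1_{H_A^-}.
\]

Let $A\in\mathcal B_j$ have side $b^3\ell$. Its core is at distance at least $\ell$ from $\partial A$ and from $\partial B$. The sites of $Y$ in its interior belong to deeper blocks of $\mathcal B$, and those blocks lie within distance $\ell/b$ of $\partial B$. So the core is at distance at least $\ell/2$ from $Y$, and $\Pp(H_A^\pm\mid\sigma_Y)\ge c$. Moreover $Y$ separates the cores of distinct members of $\mathcal B$, and distinct $G_A$ use disjoint sets of $\xi$'s. Hence the $G_A$ are independent given $\sigma_Y$.

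Condition on $\sigma_Y$. Since $S_B=S^{A,+}$ on $H_A^+$, positive association gives
\[
\Cov(S_B,\mathbf 1_{H_A^+})=\E[S^{A,+}\mathbf 1_{H_A^+}]-\E[S_B]\,\Pp(H_A^+)\ge\Pp(H_A^+)\,\E[S^{A,+}-S_B].
\]
In the same way $-\Cov(S_B,\mathbf 1_{H_A^-})\ge\Pp(H_A^-)\,\E[S_B-S^{A,-}]$. Adding, $\Cov(S_B,G_A)\ge cI_A$. The variables $S_B$ and $G_A$ have variance at most $1$, so Bessel's inequality gives $\sum_{A\in\mathcal B}I_A^2\le C$. Averaging over $\sigma_Y$, we find $j\in\{4,8,\dots,4r\}$ with
\begin{equation}\label{eq:inf}
\sum_{A\in\mathcal B_j}\E[I_A^2]\le C/r\le\eps^2,
\end{equation}
the last inequality being our choice of $r$.

\smallskip\noindent\emph{Step 2: resampling the boundary.}
For $A\in\mathcal B_j$, let $D_A$ be the rectangle obtained by doubling $A$ outwards across each side of $B$ that it meets. It consists of two squares, or of four if $A$ is in a corner. These rectangles are disjoint and cover $\partial B$. Put $Z=\bigcup_{A\in\mathcal B_j}\partial D_A$. Then
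\begin{equation}\label{eq:ring}
(Z\cup\partial B)\cap B=\bigcup_{A\in\mathcal B_j}\partial A\subset Y .
\end{equation}
Let $\tau_A$ be the configuration on $\partial B\cap(D_A\setminus\partial D_A)$. Given $\sigma_Z$, the $\tau_A$ are independent.

Write $\E'$ and $\Pp'$ for conditioning on $\sigma_{Z\cup\partial B}$. Put $\psi=\E'[S_B]$ and $J_A=\E'[S^{A,+}-S^{A,-}]$. Under $\Pp'$, the sign $S_A$ is independent of $S^{A,\pm}$, so
\[
\psi=\E'[S^{A,-}]+\Pp'(S_A=+1)\,J_A .
\]
Only the probability on the right depends on $\tau_A$. Thus changing $\tau_A$ moves $\psi$ by at most $J_A$. By \eqref{eq:ring} and the Markov property at $\partial B$, the variable $J_A$ is a conditional expectation of $I_A$. The Efron--Stein inequality given $\sigma_Z$, Jensen's inequality and \eqref{eq:inf} now yield
\begin{equation}\label{eq:ES}
\E[(\psi-h)^2]\le\sum_{A\in\mathcal B_j}\E[J_A^2]\le\eps^2 .
\end{equation}

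\smallskip\noindent\emph{Step 3: removing the crossing points.}
The set $Z$ meets $\partial B$ in at most $q=8b^{4r}$ sites. Take $\delta<b^{-4r}/4$. Let $W$ be the set of sites of $\partial B$ within distance $\delta L$ of $Z\cap\partial B$, and put $V=\partial B\setminus W$. For $k$ large, $(V,Z)$ is $\delta$-separated at scale $L$. It depends on the tree only through $j$, which takes $r$ values. Since $f'=\E[\psi\mid\sigma_V]$, the second claimed bound follows from \eqref{eq:ES}.

Both $f_B$ and $f'$ lie between the two functions $f^\pm=\E[S_B\mid\sigma_V,\sigma_W=\pm]$. The function $f^+$ is increasing, so
\[
\E[f^+]\le\E[f^+\mid\sigma_W=+]=\E[S_B\mid\sigma_W=+],
\]
and $\E[f^-]=-\E[f^+]$. Hence $\|f_B-f'\|_1\le2\E[S_B\mid\sigma_W=+]$. By Lemma~\ref{lem:points}, this is at most $\eps$ for suitable $\delta$ and $k$.
\end{proof}

\begin{corollary}[Compactness and smallness]\label{cor:reg}
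For every $\eps>0$ there are $k$ and $C_\eps$, independent of $B$, such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the functions $f_B$ of all $k$-trees on $B$ are covered by $C_\eps$ balls of radius $\eps$ in $L^1(\mu)$;
\item every $k$-tree on $B$ satisfies $\|f_B\|_1\le\eps+C_\eps m(F_B)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:reg} with a small parameter $\eta$ in place of $\eps$.

(a) Fix a pair in the list. By Lemma~\ref{lem:density}, the operator $h\mapsto\E[h\mid\sigma_V]$ on functions of $\sigma_Z$ has Hilbert--Schmidt norm at most $C_\delta$. It thus has at most $C_\delta^2/\eta^2$ singular values above $\eta$. So the image of the unit ball of $L^2$ is covered by a number of $2\eta$-balls that depends only on $\eta$. Each $f_B$ is within $2\eta$ of one of the $r$ images. Take $\eta=\eps/4$.

(b) The function $f'$ is odd and increasing. Given $\sigma_V$, the measure $\mu_R^+$ dominates $\mu$. So $\mu_R^+(f')\le\mu_R^+(F_B)$, and $\mm(f')\le\mm(F_B)$. Since $|f'|\le1$ and $|h|\le1$, Lemma~\ref{lem:comp}(b) gives
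\[
\E[f'^2]\le\eta+\E[f'h]\le\eta+\mu(f'\mid\sigma_Z=+)\le\eta+C_\delta m(F_B).
\]
Therefore $\|f_B\|_1\le\eta+2\sqrt\eta+C_\delta m(F_B)/\sqrt\eta$.
\end{proof}

We now pass from typical boundary conditions to the extreme one.

\begin{proposition}[The plus boundary]\label{prop:sm}
For every $\eps>0$ there are $k$ and $C_\eps$ such that $s(F)\le\eps+C_\eps m(F)$ for every convex combination $F$ of $k$-tree functions on a square $B$.
\end{proposition}

\begin{proof}
Since $s$ is linear and $m$ is concave, we may assume that $F=F_B$ comes from one tree. Fix $J\ge3$ and $\eta>0$, and take $k$ large in terms of both. We only consider blocks of depth at most $J$.

\smallskip\noindent\emph{Inner blocks.}
Call $A$ \emph{inner} if it does not meet $\partial B$. Then $A^*\subset B$, so Lemma~\ref{lem:comp}(b) gives
\[
\mu_B^+(f_A)=\mu_B^+(F_A)\le\mu_{A^*}^+(F_A)\le Cm(F_A).
\]
The function $|f_A|-f_A$ is decreasing, so its mean under $\mu_B^+$ is at most its mean under $\mu$, which is $\|f_A\|_1$. By Corollary~\ref{cor:reg}(b) and Lemma~\ref{lem:gain},
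\begin{equation}\label{eq:inner}
e:=\max_{A\text{ inner}}\mu_B^+(|f_A|)\le\eta+C_{J,\eta}\,m(F).
\end{equation}

\smallskip\noindent\emph{Boundary blocks.}
Let $A$ meet $\partial B$ and have depth $j\in[2,J-1]$. Let $M_0$ be obtained from $M$ by setting the arguments of the inner children to zero, and let $d=\max_i\max\partial_iM_0$. In \eqref{eq:markov}, replacing $M$ by $M_0$ changes the $\mu_B^+$-mean by at most $Ne$. The function $d\sum_iy_i-M_0(y)$ is odd and increasing. Hence
\begin{equation}\label{eq:rec}
\mu_B^+(F_A)\le d\sum_{A'\text{ a child meeting }\partial B}\mu_B^+(F_{A'})+Ne .
\end{equation}

To bound $d$, let $\Sigma'$ be a sum of independent fair signs, one for each inner child. The maximum of $\partial_iM_0$ is attained at a vertex of the cube. There it equals
\[
\sum_u\Pp(\Sigma'=u)\,\frac{g(t+u+1)-g(t+u-1)}2\ \le\ \max_u\Pp(\Sigma'=u),
\]
where $t$ is the sum of the other arguments. The inequality holds because the increments of $g$ telescope.

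A corner block has at least one inner child, so $d\le1/2$. A block meeting just one side of $B$ has $b(b-1)$ inner children. For $b\ge3$, the usual bound on the central binomial coefficient gives
\[
bd\le b\sqrt{\frac2{\pi b(b-1)}}\le\theta:=\sqrt{3/\pi}<1 .
\]
For $b=2$ we have $t=\pm1$, and the sum equals $g(2)/4+g(4)/8\le3/8$. So $bd\le\theta$ in this case too.

Let $u_j$ and $w_j$ be the largest values of $\mu_B^+(F_A)$ over the blocks of depth $j$ that meet exactly one side and exactly two sides of $B$, respectively. By \eqref{eq:rec},
\[
u_j\le\theta u_{j+1}+Ne,\qquad w_j\le\tfrac12w_{j+1}+b\,u_{j+1}+Ne .
\]
Since $u_J,w_J\le1$, we get $u_2+w_2\le C(\theta^J+e)$, with $C$ independent of $J$. As $\partial_iM\le1$, the function $\sum_{A\text{ of depth }2}F_A-F$ is odd and increasing. Thus
\[
s(F)\le\sum_{A\text{ of depth }2}\mu_B^+(F_A)\le C(\theta^J+e).
\]
Insert \eqref{eq:inner}, and take $J$ large and $\eta$ small.
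\end{proof}

\subsection{The trajectory theorem}
For a function $F$ on a square of side $L$, let $\RG F=M((F^x)_{x\in Q})$, a function on a square of side $bL$. Then $T\nu_F=\nu_{\RG F}$.

\begin{theorem}[The response does not decay]\label{thm:step}
Suppose $\lambda>b^{1/8}$. There are $k_0$ and $c_*>0$ such that every convex combination $F$ of $k_0$-tree functions on a square satisfies
\[
m(\RG F)\ge\min\{m(F),c_*\}.
\]
\end{theorem}

\begin{proof}
Lemma~\ref{lem:gain} and the translation invariance of $\mm$ give
\begin{equation}\label{eq:gain}
m(\RG F)\ge\lambda b^{-1/8}(1-s(F))^{N-1}m(F).
\end{equation}
Choose $\eps\in(0,1/2)$ with $\lambda b^{-1/8}(1-2\eps)^{N-1}\ge1$. Take $k_0\ge3$ and $C_\eps$ from Proposition~\ref{prop:sm}. If $m(F)\le\eps/C_\eps$, then $s(F)\le2\eps$, and so $m(\RG F)\ge m(F)$. Otherwise we use the bound $s(F)\le1-c$ of Lemma~\ref{lem:force}, and \eqref{eq:gain} gives $m(\RG F)\ge c^{N-1}\eps/C_\eps=:c_*$.
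\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (iii)]
Let $F_n=\RG^n\sigma_0$. It is an $n$-tree function, and $T^n\mu=\nu_{F_n}$.

(i) Since $\lambda>0$, induction shows that $F_n$ is positive on the all-plus configuration. Its square is entirely open and connected to $\partial\Lambda_R$ with probability at least $c_nR^{-1/8}$. So (P2) gives $m(F_n)>0$ for each $n$. By Theorem~\ref{thm:step}, $m(F_n)\ge\min\{m(F_{k_0}),c_*\}$ for $n\ge k_0$. Hence $\inf_nm(F_n)>0$, and Lemma~\ref{lem:crit} applies.

(iii) The function $(\bar\lambda/N)\sum_iy_i-M(y)$ is odd and increasing. By induction, $\mu_R^+(F_n)$ is at most $(\bar\lambda/N)^n$ times the sum of $\mu_R^+(\sigma_x)$ over the square. With (P4) this gives $m(F_n)\le C(\bar\lambda b^{-1/8})^n\to0$. Proposition~\ref{prop:sm} uses only $\lambda>0$, so $s(F_n)\to0$. Finally, by the Markov property, every non-empty product of distinct spins has mean at most $s(F_n)$ in absolute value under $\nu_{F_n}$.
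\end{proof}

\section{The fixed point}\label{sec:fixed}

In this section $\lambda>b^{1/8}$. Since $T$ is affine, Ces\`aro limits of $T^n\mu$ are already fixed points satisfying \eqref{eq:two}. They could, however, be mixtures over a cycle of $T$. To obtain a tail-trivial fixed point we apply Schauder's theorem to the nonlinear map $\RG$.

\paragraph{The continuum field.}
Let $\mathcal D$ be the set of squares $b^{-j}(x+U)$ with $j\ge0$ and $x\in\Z^2$, where $U=[0,1)^2$. For $A\in\mathcal D$ put
\[
X_A^{(n)}=b^{-15n/8}\sum_{y\in b^nA\cap\Z^2}\sigma_y .
\]
By \cite[Theorem~1.2]{CGN}, the field $a^{15/8}\sum_y\sigma_y\delta_{ay}$ converges in law as $a\to0$. The two-point bound in (P4) lets us approximate indicators of squares by smooth test functions, with an $L^2$ error that is small uniformly in small $a$. So $X^{(n)}$ converges in finite-dimensional distributions to a family $X=(X_A)_{A\in\mathcal D}$, the magnetizations of the limiting field. The law of $X$ is invariant under integer translations. It is also invariant under $X\mapsto(b^{-15/8}X_{bA})_A$, where magnetizations of larger squares are defined by addition, because this map sends $X^{(n)}$ to $X^{(n+1)}$.

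Let $f$ be a measurable function of $(X_A)_{A\subset U}$ with values in $[-1,1]$. For $A=z+aU$, let $f^A$ be $f$ evaluated at $(a^{-15/8}X_{z+aA'})_{A'\subset U}$. Let $A_1,\dots,A_N$ be the children of $U$, and define
\[
\RG f=M(f^{A_1},\dots,f^{A_N}).
\]
Let $\nu_f$ be the law of spins that, given $X$, are independent with means $f^{x+U}$. Scale invariance gives $T\nu_f=\nu_{\RG f}$. Finally, let $\Pi$ be conditional expectation given $(X_A)_{A\cap U=\emptyset}$.

\begin{lemma}[Continuity]\label{lem:lip}
For any two such functions $f,f'$ and any finite $E\subset\Z^2$,
\begin{align*}
\|\Pi(\RG f-\RG f')\|_1&\le N\,\|\Pi(f-f')\|_1,\\
\Bigl|\nu_f\Bigl(\prod_{x\in E}\sigma_x\Bigr)-\nu_{f'}\Bigl(\prod_{x\in E}\sigma_x\Bigr)\Bigr|&\le|E|\,\|\Pi(f-f')\|_1 .
\end{align*}
\end{lemma}

\begin{proof}
Test $\RG f-\RG f'$ against a function of the field outside $U$ bounded by $1$, and replace $f$ by $f'$ in one child at a time. By multilinearity, the $i$th change is $\E[(f-f')^{A_i}G]$, where $|G|\le1$ and $G$ depends on the field outside $A_i$. By the invariances of $X$, this is at most $\|\Pi(f-f')\|_1$ in absolute value. For the second bound, replace one factor of $\prod_{x\in E}f^{x+U}$ at a time.
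\end{proof}

\paragraph{The invariant sets.}
Let $\mathcal C_0$ be the set of odd, increasing, continuous functions of finitely many coordinates $X_A$, $A\subset U$, with values in $[-1,1]$. Define
\[
\mathcal C_{k+1}=\bigl\{M(f_1^{A_1},\dots,f_N^{A_N}):f_1,\dots,f_N\in\mathcal C_k\bigr\}.
\]
These sets decrease, and multilinearity gives $\RG(\conv\mathcal C_k)\subset\conv\mathcal C_{k+1}$. For $f\in\mathcal C_k$ and large $n$, the lattice function $f^{(n)}=f(X^{(n)})$ is a $k$-tree function on $B_n=[0,b^n)^2\cap\Z^2$. Also $(\RG f)^{(n+1)}=\RG(f^{(n)})$. Put
\[
m_\infty(f)=\liminf_{n\to\infty}m(f^{(n)}),
\]
which is a concave functional on $\mathcal C_0$.

\begin{lemma}[A starting function]\label{lem:start}
There is $f_0\in\mathcal C_0$ with $m_\infty(\RG^jf_0)>0$ for every $j\ge0$.
\end{lemma}

\begin{proof}
Under $\mu^+_{B_n^*}$, the variable $X_U^{(n)}$ has mean at least $c$, by (P4). Its second moment is at most $C$, by Lemma~\ref{lem:density} and (P4). So for a fixed large $K$, its truncation to $[-K,K]$ has mean at least $c/2$. Let $f_0$ be this truncation of $X_U$, divided by $2K$. Lemma~\ref{lem:comp}(b) gives $m_\infty(f_0)>0$.

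We have $|f_0|\le1/2$, and $M(a,\dots,a)<1$ for $a<1$. So $\sup|\RG^jf_0|<1$ for every $j$. Inequality \eqref{eq:gain}, which holds for every odd increasing function with values in $[-1,1]$, now gives the claim by induction.
\end{proof}

\begin{lemma}[Asymptotic compactness]\label{lem:compact}
For every $\eps>0$ there is $k$ such that $\Pi(\conv\mathcal C_k)$ is covered by finitely many balls of radius $4\eps$ in $L^1$.
\end{lemma}

\begin{proof}
Take $k$ and $C_\eps$ from Corollary~\ref{cor:reg}(a). Suppose $f_1,\dots,f_t\in\mathcal C_k$ satisfy $\|\Pi(f_i-f_l)\|_1>3\eps$ for $i\ne l$. For each such pair there is a continuous function $G$ of finitely many coordinates outside $U$, with $|G|\le1$ and $\E[(f_i-f_l)G]>3\eps$. For large $n$, all these inequalities hold with $X^{(n)}$ in place of $X$. Since $G(X^{(n)})$ depends on spins outside $B_n$, the Markov property gives
\[
\bigl\|\mu\bigl(f_i^{(n)}-f_l^{(n)}\mid\sigma_{\partial B_n}\bigr)\bigr\|_1>3\eps\qquad(i\ne l).
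\]
Hence $t\le C_\eps$. So $\Pi\mathcal C_k$ lies within distance $3\eps$ of a finite set. Its convex hull lies within the same distance of the convex hull of that finite set, which is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Put $c_0=\min\{c_*,m_\infty(\RG^{k_0}f_0)\}>0$. For $k\ge k_0$ define
\[
\mathcal K_k=\{f\in\conv\mathcal C_k:m_\infty(f)\ge c_0\}.
\]
These sets are convex and decreasing. Theorem~\ref{thm:step} gives $\RG\mathcal K_k\subset\mathcal K_{k+1}$. In particular $\RG^kf_0\in\mathcal K_k$, so no $\mathcal K_k$ is empty.

Let $\mathcal H_k$ be the closure of $\Pi\mathcal K_k$ in $L^1$, and put $\mathcal H=\bigcap_k\mathcal H_k$. This set is closed and convex, and it is totally bounded by Lemma~\ref{lem:compact}. Hence it is compact. The same lemma shows that the sequence $(\Pi\RG^kf_0)_k$ is totally bounded. Its limit points lie in $\mathcal H$, so $\mathcal H$ is non-empty.

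By Lemma~\ref{lem:lip}, the map $\Pi f\mapsto\Pi\RG f$ is well defined and Lipschitz on $\Pi\mathcal K_{k_0}$. Its continuous extension sends $\mathcal H_k$ into $\mathcal H_{k+1}$, and therefore sends $\mathcal H$ into itself. By Schauder's theorem it has a fixed point $h_*\in\mathcal H$.

Choose $f_k\in\mathcal K_k$ with $\Pi f_k\to h_*$. Then also $\Pi\RG f_k\to h_*$. Let $f_*$ be a weak limit point of $(f_k)$ in $L^2$. It is a function of the field in $U$ with values in $[-1,1]$, and $\Pi f_*=h_*$. Put $\nu_*=\nu_{f_*}$. By Lemma~\ref{lem:lip}, both $\nu_{f_k}$ and $T\nu_{f_k}=\nu_{\RG f_k}$ converge weakly to $\nu_*$. Since $T$ is continuous, $T\nu_*=\nu_*$.

It remains to check that $\nu_*$ is critical. For each $k$ and all large $n$ we have $m(f_k^{(n)})\ge c_0/2$. By Lemma~\ref{lem:crit}, the measure $\nu_{f_k^{(n)}}$ is then $(c,C)$-critical, with constants independent of $k$ and $n$. As $n\to\infty$ it converges weakly to $\nu_{f_k}$, because $f_k$ is bounded and continuous. So every $\nu_{f_k}$ is $(c,C)$-critical, and hence so is $\nu_*$.
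\end{proof}

\end{document}
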